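\documentclass[letterpaper,reqno,11pt]{article}
\usepackage[margin=1.0in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title{Sharp bounds for sphere tangencies, and lenses in arrangements of parabolas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that $n$ oriented spheres in $\RR^3$ determine $O(n^{3/2}k^{-3}+n^{4/3+\eps}k^{-2}+nk^{-1})$ $k$-rich pencils of contacting spheres for every $k\geq 3$. Apart from the $\eps$, this is optimal for all $n$ and $k$. Over a field of characteristic $p$ in which $-1$ is not a square, we prove the bound $O(n^{3/2}k^{-5/2}+nk^{-1})$ for $n$ up to a constant multiple of $kp^2$. This bound is attained at the top of that range and fails beyond it. Both results improve theorems of Zahl.

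The real result rests on a new planar estimate: $n$ parabolas form $O(n^{4/3+\eps})$ non-overlapping lenses. It follows that $n$ circles have $O(n^{4/3+\eps})$ points of tangency, and that $n$ points and $n$ circles have $O(n^{4/3+\eps})$ incidences.
\end{abstract}

\section{Introduction}

Throughout, $F$ is a field in which $-1$ is not a square and $p$ is its characteristic, with $p=\infty$ in characteristic zero. An \emph{oriented sphere} in $F^3$ is a quadruple $(x,y,z,r)\in F^4$, consisting of a center and a signed radius. Two oriented spheres are in \emph{contact} when
\begin{equation}\label{contact}
(x_1-x_2)^2+(y_1-y_2)^2+(z_1-z_2)^2=(r_1-r_2)^2.
\end{equation}
A \emph{pencil} is a maximal set of pairwise contacting spheres. For a finite set $\cS$ of oriented spheres, $P_k(\cS)$ denotes the number of \emph{$k$-rich} pencils, that is, pencils containing at least $k$ members of $\cS$. We ask how large $P_k(\cS)$ can be. Zahl introduced this problem and used Lie's line-sphere correspondence to prove the following.

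\begin{thm}[Zahl \cite{Zahl}]\label{zahlThm}
Let $|\cS|=n$ and $3\leq k\leq n$. If $n\leq p^2$, then $P_k(\cS)=O(n^{3/2}k^{-3/2})$. If $F=\RR$, then $P_k(\cS)=O(n^{3/2}k^{-5/2}+nk^{-1})$.
\end{thm}

The real case follows the partitioning method of Sharir, Solomon, and Zlydenko \cite{SSZ}. Over general fields there has since been substantial progress on related questions. Lewko \cite{Lewko} and Miao and Xie \cite{MX} proved the Szemer\'edi--Trotter theorem in positive characteristic (see also \cite{Yu}). Pham, Shen, Tran, and Xue \cite{PSTX} then obtained a Guth--Katz bound for $n<p^2/6$ lines in three space. Through Lie's correspondence, their theorem gives $P_k(\cS)=O(n^{3/2}k^{-2}+nk^{-1})$ if no pencil is $\sqrt n$-rich.

Before stating our results we describe the configurations that limit any such estimate. Disjoint pencils give $P_k(\cS)\geq\lfloor n/k\rfloor$. For the remaining examples we use the coordinates $(x,y,a,d)$, where $a=r+z$ and $d=r-z$. In these coordinates every line with direction $(u,v,u^2+v^2,1)$ is a pencil.

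\begin{example}\label{spaceExample}
Let $h\geq1$ be an integer with $6kh^2<p$. Let $\cS$ consist of the integer points with $|x|,|y|\leq 2kh$, $|a|\leq 3kh^2$, and $1\leq d\leq k$. Then $n\sim k^4h^4$. For $1\leq u,v\leq h$, the pencil with direction $(u,v,u^2+v^2,1)$ through an integer point $(x,y,a,0)$ with $|x|,|y|\leq kh$ and $|a|\leq kh^2$ is $k$-rich. Hence $P_k(\cS)\gtrsim k^3h^6\sim n^{3/2}k^{-3}$.
\end{example}

\begin{example}\label{planeExample}
Impose $y=v=0$ in Example \ref{spaceExample}. Then $n\sim k^3h^3$ and $P_k(\cS)\gtrsim k^2h^4\sim n^{4/3}k^{-2}$.
\end{example}

\begin{example}\label{charExample}
Let $p<\infty$ and $4kh<p$. Repeat Example \ref{planeExample}, but let $a$ range over all of $\mathbb F_p$. Then $n\sim k^2hp$ and $P_k(\cS)\geq kh^2p$. If $h$ is a small constant multiple of $p/k$, then $n$ is a small constant multiple of $kp^2$ and $P_k(\cS)\gtrsim n^{3/2}k^{-5/2}$. If $x$ and $u$ also range over $\mathbb F_p$, then $n=kp^2$ and $P_k(\cS)\geq p^3=n^{3/2}k^{-3/2}$.
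\end{example}

The spheres in the last two examples satisfy an equation of the following kind.

\begin{defn}
A \emph{linear complex} is the set of oriented spheres satisfying
\[
\alpha_0(x^2+y^2+z^2-r^2)+\alpha_1x+\alpha_2y+\alpha_3z+\alpha_4r+\alpha_5=0,
\]
where $\alpha_0,\ldots,\alpha_5\in F$ are not all zero.
\end{defn}

Our first result holds in every field.

\begin{thm}\label{fieldThm}
There is an absolute constant $c_0>0$ with the following property. Let $\cS$ be a set of $n$ oriented spheres in $F^3$, and suppose that $3\leq k\leq n\leq \max(1,c_0k)\,p^2$. Then
\begin{equation}\label{fiveHalves}
P_k(\cS)=O\big(n^{3/2}k^{-5/2}+nk^{-1}\big).
\end{equation}
If each linear complex contains at most $n_0$ members of $\cS$, then
\begin{equation}\label{three}
P_k(\cS)=O\big(n^{3/2}k^{-3}+n\,n_0^{1/2}k^{-5/2}+nk^{-1}\big).
\end{equation}
\end{thm}

By Example \ref{charExample}, the exponent $5/2$ cannot be increased, and $c_0$ cannot be replaced by $1$. In Example \ref{spaceExample} we have $n_0\leq 2n/k$ by the Schwartz--Zippel lemma, so the first term of \eqref{three} is also sharp. Over the reals we obtain a nearly complete answer with no hypothesis on $\cS$.

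\begin{thm}\label{realThm}
Let $\cS$ be a set of $n$ oriented spheres in $\RR^3$. For every $\eps>0$ and $3\leq k\leq n$,
\[
P_k(\cS)=O_\eps\big(n^{3/2}k^{-3}+n^{4/3+\eps}k^{-2}+nk^{-1}\big).
\]
\end{thm}

The first term exceeds the third only when $n>k^4$, and $n^{4/3}k^{-2}$ exceeds the third only when $n>k^3$. Thus Examples \ref{spaceExample} and \ref{planeExample} show that Theorem \ref{realThm} is optimal for all $n$ and $k$, up to the factor $n^\eps$.

The middle term comes from a planar problem. By a \emph{parabola} we mean a real polynomial of degree at most two. Two parabolas $f,g$ form a \emph{lens} if $f-g$ has degree two and has a real zero. We write $I(f,g)$ for the closed interval between the zeros, which is a single point when $f$ and $g$ are tangent. A set of lenses is \emph{non-overlapping} if any two of them that share a parabola have disjoint intervals. Let $\nu(n)$ be the largest size of such a set for a family of $n$ parabolas.

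Tamaki and Tokuyama \cite{TT} showed that $n^{4/3}\lesssim\nu(n)\lesssim n^{5/3}$. The upper bound was lowered to $O(n^{3/2})$ in \cite{ANP,MT,JJMT}, and very recently to $O(n^{13/9+\eps})$ by Chan and Zheng \cite{CZ}. We determine the exponent.

\begin{thm}\label{lensThm}
For every $\eps>0$ we have $\nu(n)=O_\eps(n^{4/3+\eps})$.
\end{thm}

\begin{cor}\label{planeCor}
For every $\eps>0$, the following hold in the real plane.
\begin{enumerate}[(i)]
\item Any $n$ parabolas can be cut into $O_\eps(n^{4/3+\eps})$ arcs, no two of which meet twice.
\item For any $n$ circles, there are $O_\eps(n^{4/3+\eps})$ points at which two of them are tangent.
\item Any $n$ points and $n$ circles form $O_\eps(n^{4/3+\eps})$ incidences.
\end{enumerate}
\end{cor}

For (ii), Ellenberg, Solymosi, and Zahl \cite{ESZ} proved the bound $O(n^{3/2})$, and the exponent $13/9+\eps$ follows from \cite{CZ}. For (iii), the previous exponents were $15/11+\eps$ \cite{AS} and $61/45+\eps$ \cite{CZ}.

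\begin{rem}
We do not know whether the $\eps$ in Theorem \ref{realThm} can be removed, or whether that theorem holds in every field when $n\leq p^2$. The case $k=2$ was settled in \cite{Zahl}, and we have nothing to add to it.
\end{rem}

\subsection{Methods}
Sections \ref{prelimSec} and \ref{fieldSec} prove Theorem \ref{fieldThm}. The interpolation step, with separate degree bounds for position and direction, is the method of Lewko and of Miao and Xie. Its version for lines in three space is due to Pham, Shen, Tran, and Xue, as is its combination with a minimal-degree argument and with Wronskians of first and second derivatives. We add two observations. First, the lines that come from a pencil are coplanar, so interpolation requires fewer conditions. Second, the interpolating polynomial then defines an umbilic hypersurface. A form of the classical proof that umbilic hypersurfaces are spheres produces a linear complex.

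Section \ref{lensSec} proves Theorem \ref{lensThm} and is independent of Sections \ref{prelimSec} and \ref{fieldSec}. The closest earlier work is \cite{CZ}, which builds on \cite{ANP}. From it we take the idea of partitioning the space of parabolas while cutting the parabolas themselves. We also take from it the device of pushing a parabola vertically onto the boundary of its cell. The new ingredient is that arcs which form few lenses with each other can be partitioned as efficiently as points in a plane. This lets us feed any bound for $\nu$ back into the argument and improve it. Section \ref{realSec} deduces Theorem \ref{realThm} and Corollary \ref{planeCor}.

\section{The line-sphere correspondence and auxiliary polynomials}\label{prelimSec}

\subsection{Pencils}
Let $E=F[i]$, with conjugation $t\mapsto\bar t$. We identify the sphere $(x,y,z,r)$ with the vector
\[
S=(a,b,c,d)=(r+z,\ x+iy,\ x-iy,\ r-z)\in E^4.
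\]
Put $|S|^2=ad-bc=r^2-x^2-y^2-z^2$, and let $\ip{\cdot}{\cdot}$ be the associated symmetric bilinear form. Then \eqref{contact} says that $|S_1-S_2|^2=0$. Lie's correspondence sends $S$ to the line $\{(t,a+bt,c+dt):t\in E\}$. Define
\[
w_t=(t\bar t,-\bar t,-t,1)\quad(t\in E),\qquad w_\infty=(1,0,0,0).
\]

\begin{lem}\label{pencilLem}
The pencils are exactly the sets $S+Fw_t$ with $t\in E\cup\{\infty\}$. Any three of the vectors $w_t$ span a three-dimensional subspace of $E^4$ on which the form is non-degenerate.
\end{lem}
\begin{proof}
A difference of spheres has $a,d\in F$ and $c=\bar b$. If it is null, it is therefore an $F$-multiple of some $w_t$. We have $2\ip{w_t}{w_{t'}}=(t-t')\overline{(t-t')}$ and $2\ip{w_t}{w_\infty}=1$, so distinct vectors $w_t$ are never orthogonal. If $S,S',S''$ are pairwise in contact, then $S'-S$ and $S''-S$ are null and orthogonal, hence proportional. This proves the first claim. The Gram determinant of three null vectors is twice the product of their three inner products, which proves the second.
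\end{proof}

We call $t$ the \emph{parameter} of the pencil $S+Fw_t$. Distinct pencils through a sphere have distinct parameters.

\subsection{Two spaces of polynomials}
We work with polynomials $f(t,S)\in E[t,a,b,c,d]$. For $u\in E^4$, we write $\partial_u$ for the derivative in $S$ in the direction $u$. Let $V(D,A)$ be the span of the linearly independent polynomials
\[
t^{j_0}(a+bt)^{j_1}(c+dt)^{j_2}b^{j_3}d^{j_4},\qquad j_0+j_1+j_2\leq D,\quad j_3+j_4\leq A,
\]
and let $V^0(D,A)$ be the span of those with $j_4=0$. The following facts are immediate.
\begin{itemize}
\item $\dim V(D,A)\geq D^3A^2/12$ and $\dim V^0(D,A)\geq D^3A/6$. Elements of these spaces have degree at most $D$ in $t$ and at most $D+A$ in $S$.
\item Both spaces are closed under every $\partial_u$. Every $f\in V^0(D,A)$ satisfies $\partial f/\partial d=t\,\partial f/\partial c$.
\item $\partial_tV(D,A)\subset V(D,A+1)$, the parameters $(D,A)$ add under multiplication, and $a,b,c,d\in V(1,1)$.
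\end{itemize}
Along a pencil with parameter $t_0\in E$, the quantities $a+bt_0$ and $c+dt_0$ are constant. Since $a+bt=(a+bt_0)+b(t-t_0)$, and likewise for $c+dt$, every $f\in V(D,A)$ has an expansion
\begin{equation}\label{expansion}
f(t,S+sw_{t_0})=\sum_{j\geq0}f_j(s)(t-t_0)^j,\qquad \deg f_j\leq A+j.
\end{equation}

\subsection{Wronskians}
The next lemma is standard; see for example \cite{GKo}.

\begin{lem}\label{wronskianLem}
Linearly independent polynomials in $E[t]$ of degree less than $p$ have non-zero Wronskian. Consequently, let $W\subset E[t]$ be a space of dimension at most $s$, consisting of polynomials of degree at most $D<p$, and let $L\geq s$. Then there are at most $sD/(L-s+1)$ points at which a non-zero element of $W$ vanishes to order at least $L$.
\end{lem}
\begin{proof}
A change of basis multiplies the Wronskian by a non-zero constant. For a monic basis with distinct degrees $d_j$, its leading coefficient is $\prod_{j<l}(d_l-d_j)\neq0$. The Wronskian of $W$ has degree at most $sD$. At each of the points in question it vanishes to order at least $L-s+1$, as we see by including the vanishing element in a basis.
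\end{proof}

\section{Rich pencils over an arbitrary field}\label{fieldSec}

A \emph{$(\kappa,h)$-configuration} is a non-empty finite bipartite graph whose vertices are spheres and pencils with parameter in $E$. A pencil may be joined only to spheres that it contains. Each pencil must have degree at least $\kappa$, and each sphere degree at least $h$. Fix such a configuration, let $m$ be its number of pencils, and fix integers $A,D$ with
\begin{equation}\label{standing}
1\leq A\leq D,\qquad \kappa\geq1000A,\qquad hA\geq1000D,\qquad p>1000D.
\end{equation}
Let $\cI$ be the ideal of polynomials $f$ such that $f(\cdot,S)$ is the zero polynomial for every sphere $S$ of the configuration.

\begin{lem}\label{interpolationLem}
Let $W$ be $V(D,A)$ or $V^0(D,A)$. If $\dim W>2A^2m$, then there are $f\in W\cap\cI$ and $u\in E^4$ with $\partial_uf\notin\cI$.
\end{lem}
\begin{proof}
For each pencil, require that $f_0=\cdots=f_{A-1}=0$ in \eqref{expansion}. This imposes at most $2A^2$ linear conditions per pencil, so there is a non-zero solution $f\in W$. For each sphere $S$, the polynomial $f(\cdot,S)$ has at least $hA>D$ zeros counted with multiplicity. Hence $f\in\cI$.

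Now take a non-zero $f\in W\cap\cI$ of least degree in $S$. This degree is positive and less than $p$, so some $\partial_uf$ is non-zero. It lies in $W$ and has smaller degree, so it is not in $\cI$.
\end{proof}

\begin{lem}\label{derivativeLem}
Let $G\in V(10D,10A)\cap\cI$, and let $S$ be a sphere of the configuration. For each pencil $S+Fw_{t_0}$ joined to $S$, the polynomials $\partial_{w_{t_0}}G(\cdot,S)$ and $\partial^2_{w_{t_0}}G(\cdot,S)$ vanish to order at least $900A$ at $t_0$. For all but at most $h/1000$ of these pencils, both polynomials are zero.
\end{lem}
\begin{proof}
In the expansion \eqref{expansion} of $G$, the coefficient $G_j$ has degree at most $10A+j$ and has at least $\kappa$ zeros. So $G_j=0$ for $j<900A$, and differentiating in $s$ gives the first claim. All the polynomials in question lie in the span of the $14$ first and second partial derivatives of $G$ at $S$. By Lemma \ref{wronskianLem}, the number of exceptional pencils is at most $140D/(900A-13)\leq h/1000$.
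\end{proof}

Suppose that $f$ is given by Lemma \ref{interpolationLem}, and define its gradient $\bn$ by $\ip{\bn}{u}=\partial_uf$. Call a sphere $S$ of the configuration \emph{regular} if $\bn(\cdot,S)\neq0$. At least one sphere is regular. By Lemma \ref{derivativeLem}, the gradient at a regular sphere is orthogonal to at least three of the vectors $w_t$. By Lemma \ref{pencilLem}, these span a non-degenerate three-dimensional space $T_S$. Thus
\begin{equation}\label{gradient}
\bn(t,S)=\phi_S(t)\,e_S,\qquad\text{where } 0\neq\phi_S\in E[t],\quad e_S\in T_S^\perp,\quad |e_S|^2\neq0.
\end{equation}
Given any other $G\in V(10D,10A)\cap\cI$, we can choose three pencils at $S$ that are exceptional for neither $f$ nor $G$. Their directions span $T_S$, so
\begin{equation}\label{transfer}
\partial_wG(\cdot,S)=0\qquad\text{for all regular $S$ and all }w\in T_S.
\end{equation}

\begin{prop}\label{firstOrderProp}
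Under \eqref{standing}, we have $m\geq D^3/(12A)$.
\end{prop}
\begin{proof}
If not, we may take $f\in V^0(D,A)$ in Lemma \ref{interpolationLem}. At a regular sphere, \eqref{gradient} shows that $\partial f/\partial c$ and $\partial f/\partial d$ are constant multiples of $\phi_S(t)$. Since $\partial f/\partial d=t\,\partial f/\partial c$, both constants are zero. Hence the coordinates $a$ and $b$ of $e_S$ vanish, and $|e_S|^2=0$. This contradicts \eqref{gradient}.
\end{proof}

\begin{prop}\label{secondOrderProp}
Assume \eqref{standing} and $m<D^3/24$. Then the configuration has a non-empty subgraph with the following properties. Its set of spheres $\cS'$ lies in a linear complex, each of its pencils has degree at least $\kappa/2$, and it has at least $h|\cS'|/2$ edges.
\end{prop}
\begin{proof}
Take $f\in V(D,A)$ from Lemma \ref{interpolationLem}. Write $\Hess(u,v)=\partial_u\partial_vf$, extended bilinearly to vectors of rational functions. Let $\Delta f$ be its trace with respect to $\ip{\cdot}{\cdot}$. Put
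\[
\rho=|\bn|^2,\qquad \pi u=u-\frac{\ip{u}{\bn}}{\rho}\,\bn,\qquad
\mu=\frac13\Big(\Delta f-\frac{\Hess(\bn,\bn)}{\rho}\Big),\qquad \lambda(u)=\frac{\Hess(u,\bn)}{\rho}.
\]
Note that $\rho(\cdot,S)\neq0$ exactly when $S$ is regular. Let $\mathcal H$ be the six-dimensional space of functions of $Y\in E^4$ spanned by $|Y|^2$, the coordinates of $Y$, and $1$. Define the $\mathcal H$-valued rational function
\[
H(t,S)=\ip{\bn}{Y-S}+\tfrac12\mu\,|Y-S|^2.
\]
In Steps 1--3, $S$ is a regular sphere and identities at $S$ are identities in $E(t)$.

\medskip\noindent\emph{Step 1: $f$ is umbilic at $S$.}
By Lemma \ref{derivativeLem}, the quadratic form $\Hess(w,w)$ vanishes at five points of the non-singular conic $|w|^2=0$ in $\mathbb P(T_S)$. So on $T_S$ it is a multiple of $|w|^2$, and taking traces shows that the multiple is $\mu$. In particular $\mu(\cdot,S)$ is a polynomial of degree at most $D$, and
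\begin{equation}\label{weingarten}
\partial_u\bn=\mu u+\lambda(u)\bn\qquad\text{at $S$, for }u\in T_S.
\end{equation}

\noindent\emph{Step 2: $H(t,S)=\phi_S(t)H_S$ for some non-zero $H_S\in\mathcal H$.}
By \eqref{gradient}, the components of $\bn\wedge\partial_t\bn$ lie in $V(2D,2A+1)\cap\cI$. Apply \eqref{transfer} with $0\neq u\in T_S$, and use \eqref{weingarten}. This gives
\[
(\mu\phi_S'-\phi_S\,\partial_t\mu)\,u\wedge e_S=0.
\]
By Lemma \ref{wronskianLem}, $\mu(\cdot,S)$ is a constant multiple of $\phi_S$, as required.

\medskip\noindent\emph{Step 3: $\partial_wH=\lambda(w)H$ at $S$, for $w\in T_S$.}
Let $\omega(w)=\partial_w\mu-\mu\lambda(w)$. From \eqref{weingarten} we obtain $\partial_wH=\lambda(w)H+\frac12\omega(w)|Y-S|^2$, so we must show that $\omega$ vanishes on $T_S$. For constant vectors $u,v$, let
\[
U=\Hess(\pi u,\pi v)-\mu\ip{\pi u}{\pi v}.
\]
By Step 1, $U$ vanishes at every regular sphere. Since $\rho^2U\in V(5D,5A)$, we have $\rho^3U\in V(7D,7A)\cap\cI$. So \eqref{transfer} gives $\partial_wU=0$ at $S$. If $u,v,w\in T_S$, then $\partial_w(\pi u)=-\mu\ip{u}{w}\bn/\rho$ at $S$, and the equation $\partial_wU=0$ reads
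\[
\partial_u\partial_v\partial_wf=\mu\big(\ip{u}{w}\lambda(v)+\ip{v}{w}\lambda(u)+\ip{u}{v}\lambda(w)\big)+\omega(w)\ip{u}{v}.
\]
Hence $\omega(w)\ip{u}{v}$ is symmetric in $u$ and $w$. As $T_S$ is non-degenerate, $\omega(w)u=\omega(u)w$. Choosing $u$ independent of $w$ gives $\omega(w)=0$.

\medskip\noindent\emph{Step 4: propagation along pencils.}
The function $\Gamma=\rho H$ is a polynomial with components in $V(5D,5A)$. It vanishes at the spheres that are not regular. At a regular sphere, $\Gamma=|e_S|^2\phi_S^3H_S$, and $\partial_w\Gamma\in E[t]H_S$ for all $w\in T_S$.

Expand $\Gamma$ along a pencil as in \eqref{expansion}. Call the pencil \emph{good} if $\Gamma_j\neq0$ for some $j\leq A$, and take the least such $j$. Then $\deg\Gamma_j\leq6A$. Call an edge of a good pencil \emph{good} if $\Gamma_j(s)\neq0$ at the corresponding sphere. At most $6A$ edges of a good pencil fail to be good.

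Consider a good edge, with sphere $S$ and parameter $t_0$. Then $S$ is regular, and $\phi_S$ vanishes to order at most $A$ at $t_0$. On the other hand, $\partial_{w_{t_0}}f=\phi_S\ip{e_S}{w_{t_0}}$ vanishes there to order at least $900A$. So $w_{t_0}\in T_S$, and both $\Gamma_j(s)$ and $\Gamma_j'(s)$ are multiples of $H_S$. Thus $\Gamma_j\wedge\Gamma_j'$, which has degree at most $12A$, has at least $\kappa-6A$ zeros and vanishes identically. By Lemma \ref{wronskianLem}, $\Gamma_j$ is a scalar polynomial times a constant vector. We conclude that the functions $H_S$ are proportional for all spheres joined to a given pencil by good edges.

If $S$ is regular, then $\phi_S^3$ has at most $3D/A$ zeros of order greater than $A$, so $S$ is joined to at least $0.99h$ good pencils. At least $99\%$ of the edges of each good pencil are good. Hence the number of good edges is at least $h/2$ times the number of regular spheres. Partition the regular spheres according to the line $EH_S$. Some class $\cS'$ carries at least $h|\cS'|/2$ good edges, and these edges form our subgraph.

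Finally, $H_S$ vanishes at $Y=S$, so a single non-zero element of $\mathcal H$ vanishes on $\cS'$. Write it as $H_1+iH_2$, where $H_1,H_2$ have coefficients in $F$ in the coordinates $(x,y,z,r)$. One of these is non-zero and defines a linear complex containing $\cS'$.
\end{proof}

We now return to a set $\cS$ of $n$ spheres. At most $n/k$ of its $k$-rich pencils have parameter $\infty$. Given $m$ of the others, join each to exactly $k$ of its spheres. Then repeatedly delete pencils of degree less than $k/2$ and spheres of degree less than $h$. If
\begin{equation}\label{pruning}
h\leq mk/(4n),
\end{equation}
then fewer than $mk$ edges are deleted, and a $(k/2,h)$-configuration remains.

\begin{prop}\label{largeKProp}
There are absolute constants $c_1>0$ and $C$ such that the following hold whenever $2000\leq k\leq n\leq c_1kp^2$.
\begin{enumerate}[(i)]
\item The estimate \eqref{fiveHalves} is valid.
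\item If $P_k(\cS)\geq C(n^{3/2}k^{-3}+nk^{-1})$, then some non-empty $\cS'\subset\cS$ lies in a linear complex and satisfies
\[
\frac{P_{\lceil k/4\rceil}(\cS')}{|\cS'|}\geq\frac{P_k(\cS)}{16n}.
\]
\end{enumerate}
\end{prop}
\begin{proof}
Let $R=\sqrt{n/k}$, so that $1\leq R\leq\sqrt{c_1}\,p$. In both parts we take $A=\min(D,\lfloor k/2000\rfloor)$.

(i) Put $D=\lceil400R\rceil$, $h=1000D/A$, and $m=\lceil4hR^2\rceil$. Then \eqref{standing} and \eqref{pruning} hold if $c_1$ is small, while $m\leq5000DR^2/A<D^3/(12A)$. By Proposition \ref{firstOrderProp}, fewer than $m$ of the $k$-rich pencils have parameter in $E$. Hence $P_k(\cS)<m+n/k\lesssim R^2(1+R/k)$.

(ii) Let $m\geq P_k(\cS)/2$ be the number of $k$-rich pencils with parameter in $E$. Put $h=mk/(4n)$ and $D=\lceil3m^{1/3}\rceil$. By (i) we have $m\lesssim R^3$, so $p>1000D$ if $c_1$ is small. Suppose that $C$ is large. If $A=D$, then $hA\geq1000D$ because $m\geq Cn/(2k)$. Otherwise the same inequality holds because $m\geq Cn^{3/2}/(2k^3)$. Now apply Proposition \ref{secondOrderProp}. Each pencil has at most $k$ edges, so the resulting subgraph has at least $h|\cS'|/(2k)$ pencils.
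\end{proof}

\begin{proof}[Proof of Theorem \ref{fieldThm}]
Let $c_0=\min(c_1/4,1/8000)$. If $k<1/c_0$, then $n\leq p^2$, and both bounds follow from Theorem \ref{zahlThm}. Otherwise \eqref{fiveHalves} is Proposition \ref{largeKProp}(i). For \eqref{three}, we may assume that part (ii) of the proposition applies. Applying part (i) to $\cS'$ then gives $P_k(\cS)/n\lesssim n_0^{1/2}k^{-5/2}+k^{-1}$.
\end{proof}

\section{Lenses in arrangements of parabolas}\label{lensSec}

We identify the parabola $f=f_0X^2+f_1X+f_2$ with the point $(f_0,f_1,f_2)\in\RR^3$. A family may contain several copies of a parabola, which count as different members. Replacing every $f$ by $f-\delta f_0$, for a small $\delta>0$, turns tangencies into pairs of crossings. After that, a non-overlapping set of lenses survives every small perturbation. So repetitions and tangencies do not affect $\nu(n)$, and they are also harmless in the following theorem.

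\begin{thm}[Agarwal et al.\ \cite{ANP}; see also {\cite[Fact 2.6]{CZ}}]\label{bicliqueThm}
Let $R$ and $B$ be families of at most $n$ parabolas each. Suppose that every $f\in R$ and $g\in B$ satisfy $f_0>g_0$ and form a lens. Then any non-overlapping set of these lenses has size $O(n^{4/3})$.
\end{thm}

We also use polynomial partitioning \cite{GK}. Given $N$ points in $\RR^d$ and $Q\geq1$, there is a non-zero polynomial $P$ of degree at most $Q$ such that each component of $\RR^d\setminus Z(P)$ contains $O(NQ^{-d})$ of the points. For any non-zero $P$ of degree at most $Q$ there are $O(Q^d)$ such components. When $d=2$, a curve of degree $D\leq Q$ meets $O(DQ)$ of them \cite{BB}.

\subsection{Arcs and cuts}
An \emph{arc} is a parabola together with an interval, called its \emph{domain}. Two arcs form a lens if their parabolas do and $I(f,g)$ lies in both domains. Let $\lambda(B)$ be the number of lenses formed by a family $B$ of arcs.

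A \emph{cut} is a point in the domain of an arc. It destroys those lenses of that arc whose interval contains the point. For $\mu\geq1$, define
\[
\Phi_\mu(B)=\min\Big(\#\{\text{cuts}\}+\mu^{-1}\#\{\text{lenses not destroyed}\}\Big),
\]
where the minimum is over all finite sets of cuts. Neither $\lambda$ nor $\Phi_\mu$ increases when arcs are deleted or replaced by sub-arcs with disjoint domains. If $B$ is partitioned into subfamilies, then the sum of their values of $\lambda$ is at most $\lambda(B)$, and the same holds for $\Phi_\mu$. By splitting at the optimal cuts, and keeping each cut as a one-point arc, we can split $B$ into at most $|B|+2\Phi_\mu(B)$ arcs that form at most $\mu\Phi_\mu(B)$ lenses.

\begin{lem}\label{cuttingLem}
Suppose that $\nu(N)\leq AN^\tau$ for all $N$, where $4/3\leq\tau\leq2$. If $|B|\leq b$ and $1\leq\mu\leq b$, then $\Phi_\mu(B)\lesssim Ab(b/\mu)^{\tau-1}$.
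\end{lem}
\begin{proof}
The \emph{ply} of a set of lenses is the largest number of them that a single cut destroys. We first show, by the sampling method of Clarkson and Shor \cite{CS}, that a set of ply at most $y\leq2b$ has size $O(Ay^2(b/y)^\tau)$.

Sample each arc with probability $1/(4y)$. Keep a lens if both of its arcs are sampled, and no other lens of the set that contains its left endpoint and shares an arc with it has both arcs sampled. This excludes at most $2y$ arcs, so each lens is kept with probability at least $1/(32y^2)$. The kept lenses are non-overlapping, so their expected number is $O(A(b/y)^\tau)$. This proves the claim.

Now repeatedly make a cut that destroys as many surviving lenses as possible, until the ply is at most $\mu$. While the ply lies in $(y,2y]$, each cut destroys more than $y$ lenses, so we make $O(Ay(b/y)^\tau)$ cuts. Summing over $y=2^j\mu$ gives $O(Ab(b/\mu)^{\tau-1})$ cuts. At the end, $O(A\mu^2(b/\mu)^\tau)$ lenses survive.
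\end{proof}

\subsection{Systems}
\begin{defn}
A \emph{system} consists of a family $R$ of red arcs, a family $B$ of blue arcs, and a set $\Lambda\subset R\times B$ of \emph{edges}, subject to three conditions.
\begin{enumerate}[(i)]
\item $f_0>g_0$ for all $f\in R$ and $g\in B$.
\item For each edge $e=(f,g)$, the interval $I_e=\{x:f(x)\leq g(x)\}$ is non-empty. Its midpoint $x_e$, called the \emph{center} of $e$, lies in the domains of $f$ and $g$.
\item Edges that share an arc have disjoint intervals.
\end{enumerate}
\end{defn}

When an arc is split, each of its edges goes to the sub-arc whose domain contains its center. Negating all parabolas exchanges the colors, so each lemma below has a mirror image. By (iii),
\begin{equation}\label{partners}
f(x_e)\leq g(x_e)<f'(x_e)\qquad\text{whenever $e=(f,g)$ and $(f',g)$ are distinct edges.}
\end{equation}

Let $\tau=\limsup_{n\to\infty}\log\nu(n)/\log n$, so that $\tau\leq3/2$ by \cite{ANP}. \emph{For the rest of this section we suppose that $\tau>4/3$}, and we derive a contradiction. Put $\theta=1/(\tau-1)\in[2,3)$.

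All objects will depend on an integer $n$ that tends to infinity along a sequence, and we pass to subsequences freely. We write $x\lessapprox y$ for $x\leq n^{o(1)}y$. The letters $a,b,N,Q,q,D,K,L$ denote fixed positive powers of $n$, with $a,b\leq n$. A system has \emph{type $(a,b,N)$} if
\[
|R|\lessapprox a,\qquad |B|\lessapprox b,\qquad |\Lambda|\gtrapprox N.
\]
By the definition of $\tau$,
\begin{equation}\label{extremal}
\text{a system of type $(a,a,N)$ must have $N\leq a^\tau$.}
\end{equation}
There is also a system of type $(n,n,n^\tau)$. Indeed, after a perturbation, sort the parabolas by leading coefficient and split them recursively at the median. This writes any non-overlapping set of lenses as a union of systems, with $2^j$ systems of size $O(n/2^j)$ at level $j$. If all systems obeyed a bound with exponent less than $\tau$, then so would $\nu$.

In a system of type $(a,b,N)$ with $N\geq n$, we may delete edges so that $|\Lambda|\leq N$. We may then split the red arcs so that each has $O(N/a)$ edges, and the blue arcs so that each has $O(N/b)$ edges. We call this \emph{regularizing}. It preserves the type and does not increase $\lambda$ or $\Phi_\mu$.

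Two consequences of our definitions will be used together. Let $\mu=b/Q^\theta\geq1$. By Lemma \ref{cuttingLem},
\begin{equation}\label{cutIn}
|B|\lessapprox b\quad\Longrightarrow\quad\Phi_\mu(B)\lessapprox bQ.
\end{equation}
Conversely, if $|B'|\lessapprox b/Q$ and $\Phi_\mu(B')\lessapprox b/Q$, then $B'$ can be split into a family $B''$ with
\begin{equation}\label{cutOut}
|B''|\lessapprox b/Q,\qquad \lambda(B'')\lessapprox(b/Q)^2Q^{1-\theta}.
\end{equation}

\begin{lem}\label{selectionLem}
Let $\Sigma_1,\Sigma_2,\ldots$ be systems made from sub-arcs of a common system, and let $M\geq1$. Suppose that they have $\gtrapprox N$ edges in total, and that each has $\lessapprox N/M$ edges. Then there is a system with $\gtrapprox N/M$ edges for which each of the quantities $|R|$, $|B|$, $\lambda(R)$, $\Phi_\mu(B)$ is $\lessapprox M^{-1}$ times its sum over the $\Sigma_j$.
\end{lem}
\begin{proof}
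Shrink the domains so that they are bounded. We can merge several systems by translating them horizontally until their domains are far apart, and all four quantities then add. Let $N_1$ be the total number of edges. Merging greedily, we obtain at most $M+1$ systems, each with $\lessapprox N_1/M$ edges. Let $\psi$ range over those of the four quantities whose sum is non-zero. By averaging, one of the merged systems satisfies
\[
\frac{|\Lambda|}{N_1}\geq\frac15\Big(\frac1{M+1}+\sum_\psi\frac{\psi}{\sum_j\psi(\Sigma_j)}\Big).
\]
This system has the required properties.
\end{proof}

\subsection{Partitioning in space and on surfaces}
Call a family \emph{$D$-algebraic} if two conditions hold. Its parabolas lie in $Z(P)$ for some non-zero $P$ of degree at most $D$, and the coefficients $f_0,f_1$ of all its members are algebraically independent over $\mathbb Q$.

\begin{lem}\label{spaceLem}
Consider a system of type $(a,b,N)$ with $N\geq Q^{10}n^{4/3}$. Then at least one of the following exists.
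\begin{enumerate}[(i)]
\item A system of type $(a/Q^3,\,b/Q,\,N/Q^3)$ with $\lambda(B)\lessapprox(b/Q)^2Q^{1-\theta}$.
\item A system of type $(a,b,N)$ with the same blue parabolas and a $Q$-algebraic red family.
\end{enumerate}
\end{lem}
\begin{proof}
Regularize the red arcs, and then extend all domains to $\RR$. Lower the red parabolas slightly and perturb them so that their coefficients are algebraically independent. Partition the red points in $\RR^3$ by a polynomial $P$ of degree at most $Q$. For an edge $e=(f,g)$, let
\[
\hat f_e=f+\max(g-f)=g+(f_0-g_0)(X-x_e)^2.
\]

Suppose first that the closed vertical segment from $f$ to $\hat f_e$ meets $Z(P)$ for at least half of the edges. Keep only these edges and the red arcs that they use. Raise each red parabola to the first point of $Z(P)$ at or above it. The intervals $I_e$ shrink but remain non-empty, so we obtain (ii).

Otherwise, keep only the edges whose segment misses $Z(P)$. For each blue $g$, the set
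\[
\{(c,x):\ c>0,\ P(g+c(X-x)^2)\neq0\}
\]
has $O(Q^2)$ components. Each component maps into one cell of the partition, and it projects to an interval of the $x$-axis. Any given $x$ lies in at most $Q+1$ of these intervals, since $P$ has degree at most $Q$ in $c$.

For each cell $\omega$, take the union of the intervals whose components map into $\omega$. Use the connected components of this union as the domains of sub-arcs of $g$. Let $B_\omega$ be the family of all these sub-arcs, as $g$ varies. If $e=(f,g)$ is an edge with $f\in\omega$, then $\hat f_e\in\omega$, so $x_e$ lies in the domain of one of these sub-arcs of $g$. We therefore get one system for each cell, and each has $\lessapprox N/Q^3$ edges.

Let $\mu=b/Q^\theta$. This is at least $1$, since $b\geq N/a\geq Q^{10}$. Within a cell, the sub-arcs of $g$ have disjoint domains, and each $x$ lies in sub-arcs of $g$ for at most $Q+1$ cells. So each cut and each lens of $B$ is inherited at most $Q+1$ times. By \eqref{cutIn},
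\[
\sum_\omega|B_\omega|\lessapprox bQ^2,\qquad\sum_\omega\Phi_\mu(B_\omega)\leq(Q+1)\Phi_\mu(B)\lessapprox bQ^2.
\]
Now Lemma \ref{selectionLem} with $M=Q^3$, followed by \eqref{cutOut}, gives (i).
\end{proof}

\begin{lem}\label{surfaceLem}
Consider a system of type $(a,b,N)$ whose red family is $D$-algebraic, where $D^2\leq Q$ and $N\geq Q^{10}n^{4/3}$. Then subfamilies of $R$ and $B$ form a system of type $(a/Q^2,\,b/Q,\,N/(D^2Q^2))$.
\end{lem}
\begin{proof}
Let $R\subset Z(P)$, with $P$ square-free of degree at most $D$. There is a non-zero polynomial $P_1(f_0,f_1)$ of degree $O(D^2)$ such that, over any connected open set where $P_1\neq0$, the surface $Z(P)$ is a union of at most $D$ continuous graphs. To obtain it, multiply the factors of $P$ that do not involve $f_2$ by the resultant in $f_2$ of the remaining factor and its $f_2$-derivative.

Partition the points $(f_0,f_1)$, $f\in R$, by a polynomial $P_2$ of degree at most $Q$. By algebraic independence, only $O(Q^2)$ of them lie on $Z(P_1P_2)$. We discard the corresponding arcs, losing $\lessapprox Q^2n$ edges. The graphs over the components of $\RR^2\setminus Z(P_1P_2)$ form $O(DQ^2)$ connected \emph{sheets}, each containing $\lessapprox a/Q^2$ red points.

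A red $f$ and a blue $g$ form a lens exactly when
\[
\delta_g(f)=(f_1-g_1)^2-4(f_0-g_0)(f_2-g_2)\geq0.
\]
The irreducible polynomial $\delta_g$ divides $P$ for at most $D$ distinct parabolas $g$. Their copies carry $\lessapprox Dn$ edges, which we discard. For any other $g$, the set $Z(P)\cap Z(\delta_g)$ projects into a plane curve of degree at most $2D$. Hence $\delta_g$ has a zero on only $O(D^2Q)$ sheets.

By Theorem \ref{bicliqueThm}, there are in total $\lessapprox DQ^2n^{4/3}$ edges $(f,g)$ for which $\delta_g$ is positive on the whole sheet of $f$. We discard these as well, and $\gtrapprox N$ edges remain. For each sheet, divide the blue arcs for which $\delta_g$ has a zero on that sheet into groups of size at most $\lceil b/Q\rceil$. We can do this with $\lessapprox D^2Q^2$ groups in total. Take the sheet and group that carry the most edges.
\end{proof}

\subsection{Partitioning arcs that form few lenses}
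The next lemma is the main step. It achieves the rate of Lemma \ref{surfaceLem}, but its hypothesis is combinatorial rather than algebraic. It also keeps track of the blue lenses.

\begin{lem}\label{smallStepLem}
Consider a system of type $(a,b,N)$ with $\lambda(R)\lessapprox L$ and $\Phi_\mu(B)\lessapprox K$. Suppose that $L\leq a^2q^{-6}$ and $N\geq q^5n^{4/3}$. Then there is a system of type $(a/q^2,\,b/q,\,N/q^2)$ whose families $R',B'$ satisfy $\lambda(R')\lessapprox L/q^2$ and $\Phi_\mu(B')\lessapprox K/q^2$.
\end{lem}
\begin{proof}
Note that $a$, $b$, $N/a$, and $N/b$ are all at least $q^5$. Regularize the system.

\medskip\noindent\emph{Step 1: slabs.}
List the distinct centers in increasing order. Those in the domain of a given red arc form a run of consecutive terms. Split this run into dyadic runs, with at most two of each length. Choose the length that accounts for the most edges. Replace each red arc by its sub-arcs over the convex hulls of its runs of that length. We retain $\gtrapprox N$ edges. The red domains are now compact intervals, any two of which are equal or disjoint. We call them \emph{slabs}.

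Define two linear orders on $R$. Both list the slabs from left to right. Within a slab, the first order lists the arcs by increasing value at the left endpoint, and the second lists them by decreasing value at the right endpoint. Ties are broken arbitrarily. Write $f\prec f'$ if $f$ precedes $f'$ in both orders. We need two facts.
\begin{enumerate}[(a)]
\item Let $f\prec f'$, with $x$ in the slab of $f$ and $x'$ in the slab of $f'$. If the slabs coincide, assume also that $f(x)<f'(x)$ and $f'(x')<f(x')$. Then $x<x'$.
\item Suppose $f$ precedes $f'$ in the first order and follows it in the second. Then they have the same slab, and either they form a lens or $f\leq f'$ throughout the slab.
\end{enumerate}
Fact (a) is clear if the slabs differ. If they coincide, then $f'-f$ is non-negative at the left endpoint and non-positive at the right endpoint, so $x'<x$ would give it three zeros. In (b), $f'-f$ is non-negative at both endpoints, so if it is negative somewhere then it has two zeros in the slab.

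\medskip\noindent\emph{Step 2: boxes.}
Let $M\in[q^2,2q^2)$ be a power of two. Divide each order into $M$ consecutive classes of size $\lessapprox a/q^2$. This assigns to each red arc a \emph{box} in $\{1,\ldots,M\}^2$. For boxes, we write $\beta\leq\beta'$ for the coordinatewise order and $\beta\ll\beta'$ for strict inequality in both coordinates. If $\beta\ll\beta'$, then $f\prec f'$ for all $f$ in $\beta$ and $f'$ in $\beta'$.

Let $\Delta=a/q^5$. Delete the edges of every red arc that forms a lens with more than $\Delta$ red arcs, or that lies in a box with at most $2\Delta$ red arcs. There are $\lessapprox L/\Delta+\Delta q^4\lesssim a/q$ such arcs, so we lose only $\lessapprox N/q$ edges.

Fix a blue arc $g$, and consider the boxes containing its red neighbors. We claim that there are no three of them with strictly increasing first coordinates and strictly decreasing second coordinates. Otherwise, take neighbors $f$ and $f''$ in the two outer boxes. The middle box contains an arc $f'$ that forms a lens with neither of them. By (b), the three arcs have the same slab and $f\leq f'\leq f''$ on it. This contradicts \eqref{partners} at the center of $(f'',g)$.

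The relation ``smaller first coordinate and larger second coordinate'' is a strict partial order. By the claim, the boxes of $g$ split into two antichains for it, and each antichain is totally ordered by $\leq$. Keep the one with more edges of $g$. We do this for every $g$.

\medskip\noindent\emph{Step 3: blocks.}
Sort the edges of each blue arc by center, and divide them into $O(q)$ consecutive \emph{blocks}, each with at most $d\lessapprox N/(bq)$ edges. Regard each block as a sub-arc whose domain is the convex hull of its centers. The blocks of a blue arc have disjoint domains. By Lemma \ref{selectionLem}, it now suffices to distribute $\gtrapprox N$ edges among systems so that
\begin{equation}\label{goal}
\begin{gathered}
\text{each system has $\lessapprox N/q^2$ edges,}\\
\text{each block is used at most once, and each red arc at most twice.}
\end{gathered}
\end{equation}
Indeed, the sums of the four quantities in that lemma are then $\lessapprox a$, $bq$, $L$, and $K$, respectively.

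Call a block \emph{flat} if at least a tenth of its edges go to a single class of one of the two orders. Suppose that flat blocks contain at least half of the edges. Assign each flat block to such a class, and keep only its edges to that class. The $2M$ classes, with their assigned blocks, give systems that satisfy \eqref{goal}.

So we may assume that non-flat blocks contain at least half of the edges, and we discard the flat ones. In each remaining block, let $\beta^-$ and $\beta^+$ be the least and greatest boxes. Keep only the edges whose box $\beta$ satisfies $\beta^-\ll\beta\ll\beta^+$. Since the block is not flat, we keep at least $3/5$ of its edges.

Let $\beta_1$ and $\beta_2$ be kept boxes from an earlier and a later block of the same blue arc. We claim that $\beta_1\ll\beta_2$. Let $\beta_1^+$ be the greatest box of the earlier block and $\beta_2^-$ the least box of the later one. If $\beta_1^+\leq\beta_2^-$, we are done. Otherwise $\beta_2^-\leq\beta_1^+$. By (a) and \eqref{partners} we cannot have $\beta_2^-\ll\beta_1^+$, so these two boxes agree in one coordinate. In that coordinate $\beta_1$ is smaller than $\beta_2^-$. Since the boxes of the arc are totally ordered, $\beta_1\leq\beta_2^-\ll\beta_2$, as claimed.

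For each block, divide the smallest rectangle that contains its kept boxes into $O(\log^2M)$ products of dyadic intervals. Keep only the edges in the most popular product. Then keep only the blocks whose product has the shape that accounts for the most edges. The products of this shape tile $\{1,\ldots,M\}^2$, and we call them \emph{cells}. There remain $N_1\gtrapprox N$ edges, and each block now belongs to one cell. If $\omega$ and $\omega'$ are the cells of an earlier and a later block of the same blue arc, then $f\prec f'$ for all $f$ in $\omega$ and $f'$ in $\omega'$.

\medskip\noindent\emph{Step 4: few blocks cross.}
To a block of $g$ in the cell $\omega$, associate the set
\[
U_\omega(g)=\{f\text{ in }\omega:\ f(x)\leq g(x)\text{ for some $x$ in the slab of $f$}\}.
\]
This set contains the neighbors of the block. Say that two blocks in the same cell \emph{cross} if neither of their sets contains the other.

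We claim that blocks of two given blue arcs $g,g'$ cross in at most three cells. Suppose they cross in $\omega_1,\ldots,\omega_4$, listed in order along $g$. Choose $f^j\in U_{\omega_j}(g)\setminus U_{\omega_j}(g')$ for odd $j$, and $f^j\in U_{\omega_j}(g')\setminus U_{\omega_j}(g)$ for even $j$. Then there are points $x_j$ in the slab of $f^j$ with
\[
g'(x_j)<f^j(x_j)\leq g(x_j)\quad(j\text{ odd}),\qquad g(x_j)<f^j(x_j)\leq g'(x_j)\quad(j\text{ even}).
\]
Suppose that $f^j$ and $f^{j+1}$ have the same slab. Since $f^{j+1}$ lies above $g$ throughout the slab when $j$ is odd, and above $g'$ when $j$ is even, we have $f^j(x_j)<f^{j+1}(x_j)$. In the same way, $f^{j+1}(x_{j+1})<f^j(x_{j+1})$. So in all cases (a) gives $x_1<x_2<x_3<x_4$. But then $g-g'$ changes sign three times, which is impossible.

Thus there are at most $3|B|^2$ ordered pairs of crossing blocks. Let
\[
w=\lceil b/q+6|B|^2d/N_1\rceil\lessapprox b/q.
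\]
Discard every block that crosses more than $w$ others. This loses at most $3|B|^2d/w\leq N_1/2$ edges.

\medskip\noindent\emph{Step 5: groups.}
In each cell, sort the blocks by the size of their sets. Divide them into consecutive groups $G_1,G_2,\ldots$ of $2w+1$ blocks, where the last group may be smaller. If $j\geq l+2$, then the set of any block in $G_l$ is contained in the set of any block in $G_j$. This is because some block of $G_{l+1}$ crosses neither of them.

For a red arc $f$ in the cell that has an edge, let $l(f)$ be the index of the first group in which some set contains $f$. Edges from $f$ to $G_j$ occur only when $l(f)\leq j$. If $l(f)\leq j-2$, then the parabola of $f$ forms a lens with the parabola of every block in $G_j$. By Theorem \ref{bicliqueThm}, each group has $\lessapprox n^{4/3}$ edges of this kind. There are $\lessapprox q^4$ groups in all, and $N\geq q^5n^{4/3}$, so we may discard these edges.

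The remaining edges lie in the systems formed by $G_j$ and $\{f:l(f)\in\{j-1,j\}\}$. Each of these has at most $(2w+1)d\lessapprox N/q^2$ edges, so \eqref{goal} holds.
\end{proof}

\begin{lem}\label{planeLem}
Consider a system of type $(a,b,N)$ with $N\geq Q^{10}n^{4/3}$. Suppose that $\lambda(R)\lessapprox a^2Q^{-2-\delta}$ for some fixed $\delta>0$. Then there is a system of type $(a/Q^2,\,b/Q,\,N/Q^2)$ with $\lambda(B)\lessapprox(b/Q)^2Q^{1-\theta}$.
\end{lem}
\begin{proof}
Fix an integer $\ell\geq4/\delta$. Put $q=Q^{1/\ell}$, $\mu=b/Q^\theta$, $L=a^2Q^{-2-\delta}$, and $K=bQ$. Then $\Phi_\mu(B)\lessapprox K$ by \eqref{cutIn}. Apply Lemma \ref{smallStepLem} $\ell$ times. Each application multiplies the ratio $L/a^2$ by $q^2$. Before the last application this ratio is $q^{-2}Q^{-\delta}\leq q^{-6}$, so the hypotheses hold throughout. The final system has the required type and satisfies $\Phi_\mu(B)\lessapprox b/Q$. Now use \eqref{cutOut}.
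\end{proof}

\subsection{Proof of Theorem \ref{lensThm}}
The conclusions of Lemmas \ref{spaceLem}(i) and \ref{planeLem} supply the hypothesis of Lemma \ref{planeLem} for the opposite color. So the lemmas can be applied in a chain.

Let $\gamma_0=(\theta-1)/2\in[1/2,1)$. Then $\gamma_0/(1-\gamma_0)=(2-\tau)/(3\tau-4)$. Since $\tau>4/3$, we have $2-\tau>6-4\tau$. We can therefore fix $\gamma\in(0,\gamma_0)$ and $J\geq1$ so that $s=\gamma+\gamma^2+\cdots+\gamma^J$ satisfies $(3\tau-4)s>6-4\tau$. Equivalently,
\begin{equation}\label{gain}
\tau(4+3s)>2(3+2s).
\end{equation}

By a \emph{red round at scale $Q$} we mean the following procedure. Apply Lemma \ref{spaceLem}, and stop if alternative (ii) occurs. Otherwise apply Lemma \ref{planeLem} $J$ times, at the scales $Q^\gamma,Q^{\gamma^2},\ldots,Q^{\gamma^J}$. The role of the red family in that lemma is played first by blue, then by red, and so on. Each application is allowed because $(\theta-1)/\gamma>2$. A round that does not stop changes the type $(a,b,N)$ to $(a/Q^\alpha,\,b/Q^\beta,\,N/Q^\sigma)$, where
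\[
\alpha=3+\gamma+2\gamma^2+\gamma^3+\cdots,\qquad\beta=1+2\gamma+\gamma^2+2\gamma^3+\cdots,\qquad\sigma=3+2s,
\]
and the first two sums end with the term in $\gamma^J$. We have $\alpha>\beta$ and $\alpha+\beta=4+3s$, so \eqref{gain} says that $\tau(\alpha+\beta)>2\sigma$. Blue rounds are defined symmetrically.

In what follows, $Q$ is always a sufficiently small positive power of $n$, and $D$ is a much smaller one. Since $\tau>4/3$, the lower bounds on $N$ required by our lemmas will then hold.

\medskip\noindent\emph{Claim 1. For some $\eps_1>0$, no system of type $(n,n,n^{\tau-\eps_1})$ has both families $n^{\eps_1}$-algebraic.}

Suppose that a system of type $(n,n,n^\tau/D)$ has both families $D$-algebraic. Apply Lemma \ref{surfaceLem} to each color in turn. We obtain a system of type $(n/Q^3,\,n/Q^3,\,n^\tau/(D^5Q^4))$. By \eqref{extremal}, $Q^{3\tau-4}\leq D^5$. This is false when $D$ is a small enough power of $Q$.

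\medskip\noindent\emph{Claim 2. For some $\eps_2>0$, no system of type $(n,n,n^{\tau-\eps_2})$ has an $n^{\eps_2}$-algebraic family.}

Suppose that a system of type $(n,n,n^\tau/D)$ has a $D$-algebraic family, say the blue one. Apply Lemma \ref{surfaceLem} to the blue family at scale $Q^{\alpha-\beta}$, and then perform a red round at scale $Q$. If $Q$ and $D$ are small enough, Claim 1 shows that the round does not stop. We obtain a system of type
\[
\big(n/Q^{2\alpha-\beta},\ \ n/Q^{2\alpha-\beta},\ \ n^\tau/(D^3Q^{\sigma+2(\alpha-\beta)})\big).
\]
By \eqref{extremal}, $Q^\eta\leq D^3$, where
\[
\eta=\tau(2\alpha-\beta)-\sigma-2(\alpha-\beta)=\Big(\frac\tau2(\alpha+\beta)-\sigma\Big)+\Big(\frac{3\tau}2-2\Big)(\alpha-\beta)>0.
\]
Again this is false when $D$ is a small enough power of $Q$.

\medskip
Finally, take a system of type $(n,n,n^\tau)$. Perform a red round and then a blue round, both at scale $Q$. If $Q$ is small enough, Claim 2 shows that neither round stops. The result has type $(n/Q^{\alpha+\beta},\,n/Q^{\alpha+\beta},\,n^\tau/Q^{2\sigma})$. Since $\tau(\alpha+\beta)>2\sigma$, this contradicts \eqref{extremal}. Hence $\tau\leq4/3$. \qed

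\section{Rich pencils over $\RR$}\label{realSec}

We first treat the three-dimensional problem. Implicit constants in this section may depend on $\eps$.

\begin{lem}\label{nullLineLem}
Let $W$ be a real vector space with a quadratic form of signature $(1,2)$, and let $\mathcal F\subset W$ be a set of $n$ points. Let $\mathcal L$ be a finite set of lines with null directions, each of which meets $\mathcal F$. Then
\begin{equation}\label{excess}
\sum_{\ell\in\mathcal L}(|\ell\cap\mathcal F|-1)\lesssim n^{4/3+\eps}.
\end{equation}
If each line contains at least $k\geq2$ points of $\mathcal F$, then $|\mathcal L|\lesssim n^{4/3+\eps}k^{-2}+nk^{-1}$.
\end{lem}
\begin{proof}
Identify $W$ with the space of parabolas, with the form $4f_0f_2-f_1^2$. After an isometry, each line of $\mathcal L$ has direction $(X-x)^2$ for some $x\in\RR$. Any two parabolas on such a line are tangent at $x$, and different lines through one parabola have different values of $x$. On each line, choose $\lfloor|\ell\cap\mathcal F|/2\rfloor$ disjoint pairs. Together these pairs form a non-overlapping set of lenses, so \eqref{excess} follows from Theorem \ref{lensThm}.

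For the second claim we may assume that $k\geq100$. Let $m=|\mathcal L|$, and partition $\mathcal F$ by a polynomial $P$ of degree at most $D=k/10$. A line that is not contained in $Z(P)$ meets at most $D+1$ cells. Applying \eqref{excess} in each cell, we see that the points outside $Z(P)$ contribute at most
\[
m(D+1)+O\big(D^3(n/D^3)^{4/3+\eps}\big)
\]
incidences.

The points on $Z(P)$ contribute at most $Dm+2n$ incidences, by the argument used for joints in \cite{KSS}. Indeed, otherwise pruning leaves a non-empty configuration in which each line has more than $D$ points and each point is on at least three lines. Take a non-zero polynomial of least degree that vanishes at these points. Its degree is at most $D$, so it vanishes on the lines. Three distinct null directions are linearly independent, so its gradient vanishes at the points. This contradicts minimality.

There are at least $km$ incidences in total, so $km\lesssim n^{4/3+\eps}k^{-1}+n$.
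\end{proof}

\begin{proof}[Proof of Theorem \ref{realThm}]
For $k<2000$, use Theorem \ref{zahlThm}. For larger $k$, by Proposition \ref{largeKProp}(ii), it suffices to prove that a set $\cS'$ contained in a linear complex satisfies
\begin{equation}\label{complexBound}
P_{k'}(\cS')\lesssim|\cS'|^{4/3+\eps}(k')^{-2}+|\cS'|/k'\qquad(k'\geq2).
\end{equation}

The map $S\mapsto[1:S:|S|^2]$ embeds the oriented spheres in Lie's quadric in $\RR\mathbb P^5$, whose form has signature $(2,4)$. Pencils map into lines on the quadric, and the linear complex maps into a hyperplane. There are three possibilities for the restriction of the form to this hyperplane.

If it has signature $(1,4)$, then the hyperplane section contains no lines. If it is degenerate, then the section is a cone, and all of its lines pass through the vertex. In that case $P_{k'}(\cS')\leq|\cS'|/(k'-1)$.

Otherwise the signature is $(2,3)$. Choose a null vector $e$ in the hyperplane that is not orthogonal to any point of $\cS'$. Choose a null vector $e'$ in the hyperplane that is not orthogonal to $e$. Their orthogonal complement $W$ in the hyperplane has signature $(1,2)$. Each point of $\cS'$ has a unique representative $e'+w+\xi e$ with $w\in W$, and $\xi$ is determined by $w$. This stereographic projection to $W$ is injective, and it takes pencils to lines with null directions. So \eqref{complexBound} follows from Lemma \ref{nullLineLem}.
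\end{proof}

\begin{proof}[Proof of Corollary \ref{planeCor}]
For (i), Theorem \ref{lensThm} and Lemma \ref{cuttingLem} give $\Phi_1\lesssim n^{4/3+\eps}$. Each surviving lens can be destroyed by one further cut.

For (ii) and (iii), represent oriented circles by triples $(x,y,r)$, with the form $r^2-x^2-y^2$. Include both orientations of each circle, and regard points as circles of radius zero. Each null line contains exactly one circle of radius zero. Two tangent circles, suitably oriented, lie on a null line, and the circle of radius zero on that line is their point of tangency. A point and a circle through it also lie on a null line, and a null line with $j$ members accounts for at most $j-1$ incidences. Both bounds now follow from \eqref{excess}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ANP} P.~K. Agarwal, E.~Nevo, J.~Pach, R.~Pinchasi, M.~Sharir, and S.~Smorodinsky. Lenses in arrangements of pseudo-circles and their applications. \emph{J. ACM}, 51:139--186, 2004.
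\bibitem{AS} B.~Aronov and M.~Sharir. Cutting circles into pseudo-segments and improved bounds for incidences. \emph{Discrete Comput. Geom.}, 28:475--490, 2002.
\bibitem{BB} S.~Barone and S.~Basu. Refined bounds on the number of connected components of sign conditions on a variety. \emph{Discrete Comput. Geom.}, 47:577--597, 2012.
\bibitem{CZ} T.~M. Chan and D.~W. Zheng. Cutting circles and parabolas into fewer pseudosegments. arXiv:2612.08300, 2026.
\bibitem{CS} K.~L. Clarkson and P.~W. Shor. Applications of random sampling in computational geometry, II. \emph{Discrete Comput. Geom.}, 4:387--421, 1989.
\bibitem{ESZ} J.~S. Ellenberg, J.~Solymosi, and J.~Zahl. New bounds on curve tangencies and orthogonalities. \emph{Discrete Anal.}, 2016.
\bibitem{GKo} V.~Guruswami and S.~Kopparty. Explicit subspace designs. \emph{Combinatorica}, 36:161--185, 2016.
\bibitem{GK} L.~Guth and N.~H. Katz. On the Erd\H{o}s distinct distances problem in the plane. \emph{Ann. of Math.}, 181:155--190, 2015.
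\bibitem{JJMT} B.~Janzer, O.~Janzer, A.~Methuku, and G.~Tardos. Tight bounds for intersection-reverse sequences, edge-ordered graphs, and applications. \emph{J. Lond. Math. Soc.}, 112:e70324, 2025.
\bibitem{KSS} H.~Kaplan, M.~Sharir, and E.~Shustin. On lines and joints. \emph{Discrete Comput. Geom.}, 44:838--843, 2010.
\bibitem{Lewko} M.~Lewko. A Szemer\'edi--Trotter theorem in arbitrary fields. arXiv:2609.27023, 2026.
\bibitem{MT} A.~Marcus and G.~Tardos. Intersection reverse sequences and geometric applications. \emph{J. Combin. Theory Ser. A}, 113:675--691, 2006.
\bibitem{MX} C.~Miao and R.~Xie. The Szemer\'edi--Trotter estimate in finite field with its applications. arXiv:2609.35190, 2026.
\bibitem{PSTX} T.~Pham, C.-Y. Shen, D.~T. Tran, and B.~Xue. Distance conjectures via incidence theorems (also titled \emph{Quadratic distances in even dimensions over prime fields}). arXiv:2610.01795, 2026.
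\bibitem{SSZ} M.~Sharir, N.~Solomon, and O.~Zlydenko. Incidences between points and curves with almost two degrees of freedom. arXiv:2003.02190, 2020.
\bibitem{TT} H.~Tamaki and T.~Tokuyama. How to cut pseudoparabolas into segments. \emph{Discrete Comput. Geom.}, 19:265--290, 1998.
\bibitem{Yu} H.-H.~H. Yu. Two proofs and a tight Szemer\'edi--Trotter theorem. arXiv:2610.10649, 2026.
\bibitem{Zahl} J.~Zahl. Sphere tangencies, line incidences, and Lie's line-sphere correspondence. \emph{Math. Proc. Cambridge Philos. Soc.}, 172, 2022. arXiv:2002.11677.
\end{thebibliography}

\end{document}
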